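\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\BB}{\mathbb B}
\newcommand{\CC}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ov}{\overline}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\spn}{\operatorname{span}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}

\title{\bf On the Gaps for Proper Holomorphic Maps between Balls with Lipschitz Boundary Values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $\BB^n$ be the unit ball of $\CC^n$, $n\ge2$, and let $\Sp$ be its boundary. A holomorphic map $F:\BB^n\to\BB^N$ is proper when $|F(z)|\to1$ as $|z|\to1$. The degree of a rational map $P/q$ in lowest terms is $\max(\deg P,\deg q)$. For $0\le k\le n-1$ put
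\[
N_k=n+(n-1)+\cdots+(n-k)=(k+1)n-\tfrac12k(k+1).
\]
The $k$-th gap interval of Huang, Ji and Yin \cite{HJY1} is $\mathcal I_k=[kn+1,N_k-1]$. It is nonempty exactly when $n\ge\frac12k(k+1)+2$. They proved gap rigidity on $\mathcal I_3$ in \cite{HJY2}, and Wang, Yue and Zhou \cite{WYZ} have recently proved it on every $\mathcal I_k$. Both results require the map to be rational or $C^3$ up to the boundary. We show that one bounded derivative, near one point, is enough.

\begin{theorem}\label{main}
Let $k\ge1$, $n\ge\frac12k(k+1)+2$ and $N\in\mathcal I_k$. Let $F:\BB^n\to\BB^N$ be a proper holomorphic map which is $C^1$, or only Lipschitz, up to the boundary near some point of $\Sp$. Then $\tau\circ F=(G,0')$ for some $\tau\in Aut(\BB^N)$, where $G:\BB^n\to\BB^{kn}$ is a proper rational map of degree at most $k$.
\end{theorem}

None of the numerical bounds can be improved.

\begin{example}
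If $Q=\sum_{j=0}^{k-1}2^{-j}|z_1|^{2j}$, then $1-(1-|z|^2)Q=|F|^2$ for a proper monomial map of degree $k$ with $kn$ components. If $Q=1+|z_1|^2+\cdots+|z_k|^2$, the same formula gives a proper monomial map with $N_k$ components. In both cases the components are distinct nonconstant monomials, so the map is not equivalent to one of the form $(G,0')$.
\end{example}

The regularity assumption can be weakened further to an integral one.

\begin{theorem}\label{general}
Let $1\le k\le n-1$ and $N<N_k$. Let $F:\BB^n\to\BB^N$ be a proper holomorphic map such that
\begin{equation}\label{H}
\sup_{0<\rho<1}\int_\Gamma|F'(\rho\zeta)|^{2k}\,dS(\zeta)<\infty
\end{equation}
for some nonempty open set $\Gamma\subset\Sp$. Then $F$ is rational. If $N\in\mathcal I_k$, the conclusion of Theorem \ref{main} holds.
\end{theorem}

Taking $k=n-1$, we see that every Lipschitz proper holomorphic map with $N<n(n+1)/2$ is rational. One would like to drop the restriction on $N$. This is impossible, whatever finite order of smoothness is assumed.

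\begin{theorem}\label{wild}
For every $n\ge2$ and $m\ge1$ there are an integer $N$ and a proper holomorphic map $F:\BB^n\to\BB^N$ of class $C^m(\ov{\BB^n})$ which is not rational.
\end{theorem}

Behind the gaps is a structural property. Call $F$ \emph{positive} if
\begin{equation}\label{pos}
1-|F(z)|^2=(1-|z|^2)|h(z)|^2
\end{equation}
for a holomorphic map $h:\BB^n\to\CC^r$. Positive maps are given by an explicit matrix formula (Lemma \ref{real}). The gap intervals stop near $N=\sqrt2\,n^{3/2}$. Positivity persists well beyond that point, and we determine asymptotically where it ends.

\begin{theorem}\label{beyond}
{\rm(1)} Let $N_*(n)$ be the least $N$ for which some proper rational map $\BB^n\to\BB^N$ is not positive. Then
\[
N_*(n)=\big(\tfrac32+O(n^{-1/9})\big)\,n^{5/3}.
\]
{\rm(2)} If $n\ge5$ and $N\le\frac38n^2+n$, every proper rational map $\BB^n\to\BB^N$ has degree at most $(N-1)/(n-1)$.
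\end{theorem}

We recall the earlier work. Linearity on the first gap was proved by Webster \cite{We} for $N=n+1$ and $C^3$ maps, by Faran \cite{Fa} for maps analytic up to the boundary, and by Huang \cite{Hu1} for $C^2$ maps. Whether $C^1$ suffices is recorded as a long-standing problem in the introduction of \cite{HJY2}. The case $k=1$ of Theorem \ref{main} answers it. The second gap is due to Huang, Ji and Xu \cite{HJX1}. Gao and Ng \cite{GN} obtained a smaller gap for every $k$. Ebenfelt \cite{Eb} reduced the gap conjecture to a conjecture on sums of squares, and this is what \cite{WYZ} proves. Thus for $C^3$ maps the gap assertion of Theorem \ref{main} belongs to \cite{WYZ}. Our proof does not use that paper. For $k\ge2$ we know of no earlier result even for $C^2$ maps.

Forstneri\v c \cite{Fo1} proved rationality for maps of class $C^{N-n+1}$. Huang \cite{Hu2} and Huang, Ji and Xu \cite{HJX2} lowered this to $C^3$ when $N\le n(n+1)/2$. In the other direction, there are non-rational proper maps that are continuous, or H\"older with a small exponent, on the closed ball \cite{Lo,Fo2,St}. Theorem \ref{wild} shows that the order of smoothness in Forstneri\v c's theorem must depend on $N$.

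The sum of squares theorem of \cite{WYZ} gives a positivity statement for ranks up to about $\sqrt2\,n^{3/2}$. Theorem \ref{beyond}(1) finds the true threshold in the case of maps. The bound in Theorem \ref{beyond}(2) is D'Angelo's degree conjecture. It was known for monomial maps \cite{LP} and for $N\le4n-6$, $n\ge7$ \cite{JY}.

We now outline the proof of Theorem \ref{general}. The Chern--Moser normalization used in \cite{Hu1,HJY2} needs more derivatives than we have. We work instead with the difference $X$ between the Poincar\'e metric and the pull-back of the target metric. Yuan and Zhang \cite{YZ} studied its boundary values for smoother maps. Parseval's identity on small tangential discs gives, almost everywhere on $\Gamma$, a form of the CR Gauss equation (compare \cite{Hu1,EHZ}). This bounds the rank of $X$ at the boundary. Since $X$ is closed and nonnegative, Green's formula carries the bound into the ball. Huang's partial linearity \cite{Hu2} and rationality follow from it. The rigidity of Sobolev isometric immersions \cite{JP} is a real analogue of this step. The gaps then come from counting the positive and negative squares of one Hermitian form.

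\section{Notations and Preliminaries}

We write $dS$ for the normalized measure on $\Sp$, and $H_\zeta=\{v\in\CC^n:\la v,\zeta\ra=0\}$. For a proper holomorphic map $F$ put
\[
Q(z,\ov w)=\frac{1-\la F(z),F(w)\ra}{1-\la z,w\ra},\qquad
X_z(v)=\sum_{i,j}\frac{\p^2\log Q(z,\ov z)}{\p z_i\p\ov z_j}\,v_i\ov v_j .
\]
Then
\begin{equation}\label{X}
X_z(v)=\|v\|_z^2-\|F'(z)v\|^2_{F(z)},\qquad
\|v\|_z^2=\frac{|v|^2}{1-|z|^2}+\frac{|\la v,z\ra|^2}{(1-|z|^2)^2}.
\end{equation}
So $X$ is invariant under automorphisms of both balls, and $X\ge0$ by the Schwarz lemma. Let $\kappa=\kappa(F)$ be the maximal rank of $X_z$ for $z\in\BB^n$. We write $\sigma_k$ for the $k$-th elementary symmetric function of the eigenvalues of a Hermitian form.

We use two published theorems.

\begin{theorem}[{\cite[Theorem 1.4]{Fo1}}]\label{Fo}
A proper holomorphic map $\BB^n\to\BB^N$, $n\ge2$, that extends holomorphically past one point of $\Sp$ is rational.
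\end{theorem}

\begin{theorem}[{\cite[Theorem 16]{RS}}]\label{RS}
Let $Y_1,\dots,Y_l$ be smooth real vector fields on a manifold which, with their brackets, span every tangent space. Let $1<p<\infty$ and let $\Gamma_1\Subset\Gamma$ be open sets. Then for smooth $u$,
\[
\|Y_iY_ju\|_{L^p(\Gamma_1)}\le C\Big(\big\|\textstyle\sum_iY_i^2u\big\|_{L^p(\Gamma)}+\|u\|_{L^p(\Gamma)}\Big).
\]
\end{theorem}

The next lemma is the finite-dimensional case of the realization theorem of \cite{BTV}.

\begin{lemma}\label{real}
Let $n\ge1$, and suppose that \eqref{pos} holds with $h:\BB^n\to\CC^r$. Let $\mathsf Z:\CC^r\to\CC^{nr}$ be the map $x\mapsto z\otimes x$. Then there are constant matrices such that
\[
F(z)=\mathsf D+\mathsf C\mathsf Z(I-\mathsf A\mathsf Z)^{-1}\mathsf B .
\]
Hence $\deg F\le r$, and $F(\BB^n)$ lies in an affine subspace of dimension at most $nr$.
\end{lemma}

\begin{proof}
Polarizing \eqref{pos} shows that $(z\otimes h(z),1)\mapsto(h(z),F(z))$ extends to a linear isometry on the span of these vectors. Extend it by zero on the orthogonal complement. We get a contraction with $h=\mathsf A\mathsf Zh+\mathsf B$ and $F=\mathsf C\mathsf Zh+\mathsf D$. Solve for $h$ and apply Cramer's rule.
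\end{proof}

\begin{lemma}\label{slice}
Let $g$ be a homogeneous polynomial map of positive degree on a vector space $E$, and let $a$ be the maximal rank of its differential. Then $\spn g(E')=\spn g(E)$ for some subspace $E'\subset E$ of dimension $a$.
\end{lemma}

\begin{proof}
If $a=0$, then $g=0$. Otherwise pick $Z$ with $g(Z)\ne0$ and $\operatorname{rank}dg_Z=a$. By Euler's identity $Z\notin\ker dg_Z$, so this kernel has a complement $E'$ containing $Z$. Then $g(E')$ is dense in the irreducible $a$-dimensional variety $\ov{g(E)}$.
\end{proof}

\section{Analysis on small tangential discs}

This section proves the following rank bound.

\begin{theorem}\label{rank}
Let $1\le k\le n-1$ and $N<N_k$. If a proper holomorphic map $F:\BB^n\to\BB^N$ satisfies \eqref{H}, then $\kappa(F)\le k-1$.
\end{theorem}

Composing with an automorphism preserves \eqref{H}, so we assume $F(0)=0$. Then $|F(z)|\le|z|$. Let $f$ be the radial limit of $F$, so that $|f|=1$ almost everywhere. Fix open sets $\Gamma_0\Subset\Gamma_1\Subset\Gamma$, where $\Gamma_0=\{\zeta\in\Sp:\operatorname{Re}\la\zeta,\zeta_0\ra>c_0\}$ with $\zeta_0\in\Sp$ and $0<c_0<1$.

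Give $\Sigma=\{(\zeta,v):\zeta\in\Sp,\ v\in H_\zeta,\ |v|=1\}$ its unitarily invariant probability measure, and let $\Sigma_i$ be the part over $\Gamma_i$. The maps $(\zeta,v)\mapsto(\zeta,e^{it}v)$ and
\[
R_\theta(\zeta,v)=(\zeta\cos\theta+v\sin\theta,\ -\zeta\sin\theta+v\cos\theta)
\]
commute with the unitary group, so they preserve this measure.

\begin{lemma}\label{taylor}
There are $A_\zeta(v),B_\zeta(v),C_\zeta\in L^{2k}(\Sigma_1,\CC^N)$, respectively linear, homogeneous quadratic and constant in $v$, such that as $\theta\to0$,
\[
f(\zeta\cos\theta+v\sin\theta)=f(\zeta)+\theta A_\zeta(v)+\theta^2\big(B_\zeta(v)+C_\zeta\big)+o(\theta^2)
\quad\text{in }L^{2k}(\Sigma_0).
\]
\end{lemma}

\begin{proof}
The fields $T_{ab}=\ov z_a\p_b-\ov z_b\p_a$ span $H_\zeta$ at each point of $\Sp$. For holomorphic $u$ one has
\[
T_{ab}T_{cd}u=u''(T_{ab},T_{cd}),\qquad
\sum_{a<b}(T_{ab}\ov T_{ab}+\ov T_{ab}T_{ab})u=-(n-1)\,u'(z)z .
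\]
Apply Theorem \ref{RS} to the real and imaginary parts of the $T_{ab}$ and to $F_\rho(z)=F(\rho z)$. By \eqref{H}, the functions
\[
F_\rho'(\zeta)v,\qquad\tfrac12F_\rho''(\zeta)(v,v),\qquad-\tfrac12F'_\rho(\zeta)\zeta
\]
are bounded in $L^{2k}(\Sigma_1)$. Let $A,B,C$ be their weak limits along a sequence $\rho\to1$. Taylor's formula on a great circle reads
\[
F_\rho(\zeta\cos\theta+v\sin\theta)=F_\rho(\zeta)+\theta F'_\rho(\zeta)v+\int_0^\theta(\theta-s)\,\Phi_\rho\circ R_s(\zeta,v)\,ds,
\]
where $\Phi_\rho=F''_\rho(\zeta)(v,v)-F'_\rho(\zeta)\zeta$. For small $\theta$ this identity passes to the limit on $\Sigma_0$, with $\Phi=2(B+C)$ in place of $\Phi_\rho$. Finally, $\Phi\circ R_s\to\Phi$ in $L^{2k}(\Sigma_0)$ as $s\to0$.
\end{proof}

For $(\zeta,v)\in\Sigma$ and small $\theta>0$, expand
\[
F(\zeta\cos\theta+\tau v\sin\theta)=\sum_{j\ge0}a_j\tau^j,\qquad|\tau|<1 .
\]
The coefficient $a_j$ is a homogeneous polynomial of degree $j$ in $v$. Since $F$ is proper, this function of $\tau$ has boundary values of norm one. Therefore
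\begin{equation}\label{inner}
\sum_{j\ge0}|a_j|^2=1,\qquad\sum_{j\ge0}\la a_{j+l},a_j\ra=0\quad(l\ge1).
\end{equation}
Put $z=\zeta\cos\theta$ and $\mu=1-|a_0|^2$, so that $\mu\ge\sin^2\theta$. By \eqref{X} and \eqref{inner},
\begin{equation}\label{Xdisc}
X_z(v)=\frac1{\sin^2\theta}\Big(\frac1\mu\sum_{j\ge2}|a_j|^2-\frac{|\la a_1,a_0\ra|^2}{\mu^2}\Big).
\end{equation}

\begin{lemma}\label{gauss}
There is a sequence $\theta\to0$ along which
\[
\int_{\Gamma_0}\sigma_k\big(X_{\zeta\cos\theta}|_{H_\zeta}\big)\,dS(\zeta)\to0 .
\]
\end{lemma}

\begin{proof}
Since $F_\rho\to f$ in $L^2(\Sp)$, for almost every $(\zeta,v)$ the $a_j$ are the Fourier coefficients of $t\mapsto f(\zeta\cos\theta+e^{it}v\sin\theta)$. By Lemma \ref{taylor} and Parseval's identity,
\[
E_\theta:=\theta^{-4}\Big(|a_1-\theta A(v)|^2+|a_2-\theta^2B(v)|^2+\sum_{j\ge3}|a_j|^2\Big)\to0\quad\text{in }L^k(\Sigma_0).
\]
Choose a sequence $\theta\to0$ along which the norms of $E_\theta$ are summable. Then $E_\theta\to0$ almost everywhere, and $E_\theta\le E^*$ for some $E^*\in L^k(\Sigma_0)$. By \eqref{Xdisc},
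\[
0\le X_z(v)\le C\big(|B(v)|^2+E^*\big).
\]
Averaging over $v$ bounds the trace of $X_z|_{H_\zeta}$ by a fixed function in $L^k(\Gamma_0)$. By dominated convergence, it suffices to show that the integrand tends to zero almost everywhere.

Fix $\zeta$ such that $a_0\to f=f(\zeta)$, $|f|=1$, and $E_\theta(\zeta,v)\to0$ for almost every $v$. For those $v$, \eqref{inner} gives
\[
\mu=\theta^2|A(v)|^2+o(\theta^2),\qquad
\la a_1,a_0\ra=-\theta^3\la B(v),A(v)\ra+o(\theta^3),\qquad
\la a_2,a_0\ra=o(\theta^3).
\]
Dividing the last two relations by $\theta$ and $\theta^2$ shows that $A(v)$ and $B(v)$ are orthogonal to $f$. Since $\mu$ does not depend on $v$, the first relation shows that $|A(v)|^2$ is a constant $\lambda\ge1$ on unit vectors. Since $\la a_1,a_0\ra$ is linear in $v$, the second shows that $\la B(v),A(v)\ra$ agrees on unit vectors with a linear form $\ell(v)$. By homogeneity and polarization,
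\[
\la A(v),A(w)\ra=\lambda\la v,w\ra,\qquad\la B(v),A(w)\ra=\ell(v)\la v,w\ra\qquad(v,w\in H_\zeta).
\]
Hence the quadratic map $B^\perp(v)=B(v)-\lambda^{-1}\ell(v)A(v)$ takes its values in the orthogonal complement of the $n$-dimensional space $\CC f\oplus A(H_\zeta)$.

By \eqref{Xdisc}, for almost every unit vector $v$,
\[
X_z(v)\to\lambda^{-1}|B(v)|^2-\lambda^{-2}|\ell(v)|^2=\lambda^{-1}|B^\perp(v)|^2 .
\]
So $X_z|_{H_\zeta}$ converges to a Hermitian form $X^*\ge0$ which satisfies the Gauss equation
\[
\lambda X^*(v)\,|v|^2=|B^\perp(v)|^2\qquad(v\in H_\zeta).
\]
Let $j$ be the rank of $X^*$. In unitary coordinates diagonalizing $X^*$, the left side is a positive combination of the squared moduli of $(n-1)+\cdots+(n-j)$ distinct monomials. The coefficient matrix of the right side has rank at most $N-n$. Thus $N\ge N_j$. It follows that $j<k$ and $\sigma_k(X^*)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rank}]
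Write $dd^c=i\p\ov\p$, and put
\[
\omega=dd^c\log Q,\qquad\beta=dd^c|z|^2,\qquad T=\omega^k\wedge\beta^{n-k-1}.
\]
The form $T$ is closed and positive. The function $\psi=\max(\operatorname{Re}\la z,\zeta_0\ra-c_0,0)^3$ is nonnegative, convex and $C^2$. Stokes' theorem, applied to $(\psi\,d^c|z|^2+(\rho^2-|z|^2)\,d^c\psi)\wedge T$, gives
\[
\int_{|z|=\rho}\psi\,d^c|z|^2\wedge T=\int_{|z|<\rho}\psi\,\beta\wedge T+\int_{|z|<\rho}(\rho^2-|z|^2)\,dd^c\psi\wedge T .
\]
The last integral is nonnegative. On the sphere $|z|=\rho$ the form $d^c|z|^2$ annihilates the complex tangent space, so only the restriction of $\omega$ to that space enters the left side. Therefore
\[
\int_{|z|<\rho}\psi\,\sigma_k(X)\,dV\le C\int_{\Gamma_0}\sigma_k\big(X_{\rho\zeta}|_{H_\zeta}\big)\,dS(\zeta),
\]
with $C$ independent of $\rho<1$. By Lemma \ref{gauss}, $\sigma_k(X)=0$ wherever $\psi>0$. By real analyticity it vanishes on all of $\BB^n$. Since $X\ge0$, its rank is less than $k$.
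\end{proof}

\section{Partial linearity and the signature of the quotient}

We first show that a rank bound in the interior forces rationality, with no boundary regularity at all. For $C^3$ maps, the corresponding statements are in \cite{Hu2,HJX2}.

\begin{proposition}\label{partial}
Let $F$ be a proper holomorphic map with $\kappa=\kappa(F)<n$. Then $F$ is rational. Moreover, near some point of $\BB^n$ there are holomorphic coordinates $(t,y)\in\CC^\kappa\times\CC^{n-\kappa}$ and a zero-free holomorphic function $u$ such that
\begin{equation}\label{factor}
Q(z,\ov w)=u(z)\,\widetilde Q\big(t(z),\ov{t(w)}\big)\,\ov{u(w)} .
\end{equation}
\end{proposition}

\begin{proof}
We claim that, for $v\ne0$, $X_z(v)=0$ if and only if $F(z+\tau v)$ has the form $F(z)+\tau b/(1-c\tau)$. Both conditions are invariant under automorphisms, so let $z=0$, $F(0)=0$ and $|v|=1$. If $|F'(0)v|=1$, Parseval's identity gives $F(\tau v)=\tau F'(0)v$. Conversely, if $F(\tau v)=\tau b/(1-c\tau)$, properness gives $|b|=|1-c\tau|$ for all $|\tau|=1$. Hence $c=0$ and $|b|=1$. This proves the claim.

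It also shows that, in this normalization, $F$ is a linear isometry on $\BB^n\cap\ker X_0$. So for any $z$, the restriction of $F$ to $\BB^n\cap(z+\ker X_z)$ is induced by a linear map of homogeneous coordinates which preserves the indefinite Hermitian forms up to a factor.

Let $c_j(z,v)$ be the Taylor coefficients of $F(z+\tau v)$, and consider the holomorphic equations
\[
c_i\otimes c_{j+1}=c_{i+1}\otimes c_j\qquad(i,j\ge1).
\]
If $c_1\ne0$, they say that $(c_j)_{j\ge1}$ is a geometric progression. If $c_1=0$, they force $c_j=0$ for all $j\ge1$, and then $v=0$ by properness. By the claim, $\{(z,v):X_z(v)=0\}$ is a complex analytic set.

Neither conclusion is affected by automorphisms, and the case $\kappa=0$ is clear. So assume that $\kappa\ge1$, that $F(0)=0$ and that $\ker X_0=\{0\}\times\CC^{n-\kappa}$. Near $0$ we have $\ker X_z=\{(\Lambda(z)y,y)\}$ with $\Lambda$ continuous and $\Lambda(0)=0$. For each $y$ the graph of $z\mapsto\Lambda(z)y$ is an analytic set. Hence $\Lambda$ is holomorphic.

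Put $z(t,y)=(t+\Lambda(t,0)y,\ y)$. For small $t$ and all $y$ with $z(t,y)\in\BB^n$, we have
\begin{equation}\label{leaf}
F(z(t,y))=a(t)+\frac{b(t)y}{1+c(t)y},
\end{equation}
where $b(t)$ is injective and $c(0)=0$. The coefficients $a,b,c$ are holomorphic in $t$, as one sees from the $2$-jet in $y$ at $y=0$. Since the Hermitian forms are preserved up to a factor, $|1+c(t)y|^2\,Q(z(t,y),\ov{z(t,y)})$ does not depend on $y$. Polarization gives \eqref{factor}.

The Jacobian of $z(t,y)$ at $t=0$ is a holomorphic polynomial in $y$ with value $1$ at $y=0$. So it is nonzero at some unit vector $y_0$. Then \eqref{leaf} extends $F$ holomorphically past the boundary point $(0,y_0)$, and Theorem \ref{Fo} applies.
\end{proof}

For the rest of this section, $F=P/q$ is a proper rational map of degree $d$, in lowest terms. Let $\mathcal F$ be the homogenization of $(q,P)$. Write $[Z,W]=-Z_0\ov W_0+\sum_{i\ge1}Z_i\ov W_i$, in source and target alike. As $[\mathcal F(Z),\mathcal F(Z)]$ vanishes on the null cone, we can write
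\begin{equation}\label{quot}
[\mathcal F(Z),\mathcal F(W)]=[Z,W]\sum_{j=1}^r\epsilon_j\,g_j(Z)\ov{g_j(W)},\qquad\epsilon_j=\pm1,
\end{equation}
where $g_1,\dots,g_r$ are linearly independent forms of degree $d-1$. On $Z_0=W_0=1$ the sum equals $q(z)\ov{q(w)}\,Q(z,\ov w)$. So $F$ is positive exactly when all $\epsilon_j=1$, and in that case \eqref{pos} holds with $h=g/q$, where $g=(g_1,\dots,g_r)$.

Let $V$ be the span of the $g_j$. For $0\le j\le n$, let $r_j$ be the maximal dimension of $V|_E$ over subspaces $E\subset\CC^{n+1}$ of dimension $j+1$. Give $\mathcal H=\CC^r\otimes\CC^{n+1}$ the tensor product of the forms $\operatorname{diag}(\epsilon_j)$ and $[\cdot,\cdot]$. Put
\[
U=\spn\{g(Z)\otimes Z:Z\in\CC^{n+1}\},\qquad s=\dim\mathcal H/U .
\]
By \eqref{quot}, the form on $U$ has at most $N$ positive squares and at most one negative square.

Part (2) of the next lemma is a Macaulay-type estimate. Estimates of this kind, and restriction to flags, are used in \cite{GH,GN,WYZ}.

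\begin{lemma}\label{count}
\begin{enumerate}
\item[\rm(1)] We have $r_0=1$, $r_1\ge d$, $r_j\ge\min(r,j+1)$, and $r_j=r$ for $j\ge\kappa$.
\item[\rm(2)] $s\le\sum_{j<\kappa}(r-r_j)$.
\item[\rm(3)] $N+1\ge r(n+1)-2s$.
\item[\rm(4)] If $F$ is positive, then $N\ge r_0+\cdots+r_{n-1}$. If not, then $s\ge n+r-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Clearly $r_0=1$. Choosing points at which the values of $g$ are independent gives $r_j\ge\min(r,j+1)$. If $\kappa<n$, then by \eqref{factor} the ratios of elements of $V$ depend only on $t$. So in every case $dg$ has rank at most $\kappa+1$. Lemma \ref{slice} gives $r_\kappa=r$ when $d>1$, and $r=1$ when $d=1$.

Next restrict $F$ to a generic line meeting $\BB^n$. After an affine change of parameter, we get a map $\varphi$ of degree $d$ from the unit disc into $\BB^N$. The kernel $(1-\la\varphi(\tau),\varphi(\tau')\ra)/(1-\tau\ov{\tau'})$ is positive semidefinite, because $(u_i)\mapsto\sum\varphi_iu_i$ is a contraction of Hardy spaces. Its rank is at most $r_1$. Lemma \ref{real} gives $d\le r_1$.

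(2) Let $W$ be the span of the products $Z_ig_j$, so that $\dim U=\dim W$. Take a generic flag $E_0\subset\cdots\subset E_n$ with $\dim E_j=j+1$. The restriction $W|_{E_j}\to W|_{E_{j-1}}$ is onto. Its kernel contains $\ell\,V|_{E_j}$, where $\ell$ is a linear form defining $E_{j-1}$ in $E_j$. Hence $\dim W\ge r_0+\cdots+r_n$, and (2) follows from (1).

(3) The form on $\mathcal H$ is nondegenerate. Passing to $U$ removes at most $s$ positive squares and at most $s$ negative squares.

(4) If $F$ is positive, $\mathcal H$ has $nr$ positive squares. So $N\ge nr-s$, and we apply (2). Otherwise $\mathcal H$ has at least $n+r-1$ negative squares, of which at most one survives on $U$.
\end{proof}

Part (4) will give $r\gtrsim n^{1/2}$ for a map that is not positive. This is enough for the gaps. Theorem \ref{beyond}(1) needs the sharper bound below. Its proof combines the ideas of Terracini's lemma on secant varieties and of Amitsur's lemma \cite{Am} on locally linearly dependent operators.

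\begin{proposition}\label{tensor}
If $F$ is not positive, then $n-1\le(2r/3)^{3/2}+3r^{4/3}$.
\end{proposition}

\begin{proof}
Note that $d\ge2$. Let $\mathcal M(\lambda,Z)$ be the class of $\lambda\otimes Z$ in $\mathcal H/U$. For a subspace $E\subset\CC^{n+1}$, let $\varrho(E)$ be the maximal rank of $\mathcal M(\lambda,\cdot)$ over $\lambda\in\spn g(E)$. If $\lambda$ is a negative vector in $\CC^r$, then $\lambda\otimes\{Z_0=0\}$ is negative definite. It therefore meets $U$ in dimension at most one, and $\varrho(\CC^{n+1})\ge n-1$.

Put $T_Z=dg_Z(\CC^{n+1})$. Differentiating $\mathcal M(g(Z),Z)=0$ gives
\begin{equation}\label{image}
\operatorname{Im}\mathcal M(g(Z),\cdot)=\mathcal M(T_Z,Z).
\end{equation}
In particular, $\varrho(E)\le r\dim E$.

Let $t_j(E)$ be the maximal dimension of $dg_{Z_1}(E)+\cdots+dg_{Z_j}(E)$ over $Z_1,\dots,Z_j\in E$, and let $\alpha_j(E)=t_j(E)-t_{j-1}(E)$. The maxima are attained at generic points, so the $\alpha_j(E)$ are nonincreasing in $j$. Their sum is at most $r$, whence $\alpha_j(E)\le r/j$. We need the following fact.

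\smallskip
$(*)$ \emph{For each $j\ge0$ there is a subspace $E'\subset E$ of dimension $\alpha_{j+1}(E)$ such that the vectors $g(Z_1)+\cdots+g(Z_j)+\mu$, with $Z_i\in E$ and $\mu\in\spn g(E')$, cover a nonempty open subset of $\spn g(E)$.}

\smallskip
To prove it, fix generic $Z_1,\dots,Z_j\in E$, and let $\pi$ be the quotient map by $\sum dg_{Z_i}(E)$. The differential of $\pi\circ g|_E$ has maximal rank $\alpha_{j+1}(E)$. Take $E'$ from Lemma \ref{slice}. The sum in $(*)$ then has surjective differential at $(Z_1,\dots,Z_j,0)$, which proves $(*)$.

Write $\alpha_j=\alpha_j(\CC^{n+1})$ and $i=\lfloor r^{1/3}\rfloor$. Let $Y$ be a sum of $i$ generic spaces $T_Z$, and let $b=\dim Y$. For every $Z$ we have
\[
\dim T_Z\le b,\qquad\dim(T_Z+Y)/Y\le\alpha_{i+1}\le r^{2/3}.
\]
Thus, by \eqref{image}, $\mathcal M(g(Z),\cdot)$ has rank at most $b$. If $Z\in E$, it has rank at most $r^{2/3}$ modulo the space $\mathcal M(Y,E)$, whose dimension is at most $b\dim E$. Applying $(*)$ to $E$ with $j=\lfloor r^{2/3}\rfloor$, we obtain
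\[
\varrho(E)\le b\dim E+jr^{2/3}+\frac{r^2}{j+1}\le b\dim E+2r^{4/3}.
\]
Now apply $(*)$ to $\CC^{n+1}$ with an arbitrary $j$. It gives
\[
\varrho(\CC^{n+1})\le b\,(j+\alpha_{j+1})+2r^{4/3}.
\]
Let $\Delta=\min_{j\ge i}(j-i+\alpha_{j+1})$. Then
\[
r-b\ge\sum_{j\ge i}\alpha_{j+1}\ge\Delta+(\Delta-1)+\cdots+1\ge\Delta^2/2 .
\]
Since $bi\le r^{4/3}$, we get $\varrho(\CC^{n+1})\le b\sqrt{2(r-b)}+3r^{4/3}$. The first term is largest at $b=2r/3$, where it equals $(2r/3)^{3/2}$.
\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{general} and \ref{beyond}}

{\bf Step (I): Rationality and the gaps.}
A map which is Lipschitz near a boundary point satisfies \eqref{H} for every $k$. So Theorem \ref{main} is contained in Theorem \ref{general}. Let $F$ be as in the latter. Theorem \ref{rank} gives $\kappa\le k-1$, and $F$ is rational by Proposition \ref{partial}.

Suppose now that $N\in\mathcal I_k$, so that $n\ge\frac12k(k+1)+2$. Assume that $F$ is not positive. By Lemma \ref{count}, $n+r-2\le s\le\frac12r(r-1)$. Hence
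\[
\tfrac12(r-1)(r-2)\ge n-1>\tfrac12k(k+1),
\]
and $r\ge k+3$. Since $\kappa\le k-1$, the same lemma gives $s\le(k-1)r-\frac12k(k-1)$. As $n+3-2k>0$, it follows that
\[
N+1\ge r(n+3-2k)+k(k-1)\ge(k+3)n-k^2-4k+9\ge N_k+\tfrac12(k^2-5k+26).
\]
This contradicts $N<N_k$. So $F$ is positive.

If $r\ge k+1$, Lemma \ref{count} gives $N\ge\sum_{j<n}\min(k+1,j+1)=N_k$, again a contradiction. Hence $r\le k$. By Lemma \ref{real}, $\deg F\le k$ and $F(\BB^n)$ lies in an affine subspace of dimension at most $kn$. An automorphism of $\BB^N$ moves this subspace into $\CC^{kn}\times\{0\}$. This proves Theorems \ref{main} and \ref{general}.\hfill$\Box$

\medskip\noindent
{\bf Step (II): The degree bound.}
A rational map is holomorphic near a generic boundary point, so Theorem \ref{rank} applies to it. Let $k=\lfloor(n+3)/2\rfloor$. For $n\ge5$ we have $k\le n-1$. Also $N_k$ equals $\frac38n^2+\frac54n-1$ for even $n$ and $\frac38n^2+\frac32n-\frac{15}8$ for odd $n$. In both cases $N<N_k$, and so $2\kappa\le n+1$.

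If $\kappa=0$, then $d=1$. Otherwise Lemma \ref{count} gives $r\ge d$ and $s\le(r-1)+(\kappa-1)(r-d)$. Therefore
\[
N+1\ge r(n+1)-2s\ge d(n-1)+2+(r-d)(n+1-2\kappa)\ge d(n-1)+2 .
\]
This proves Theorem \ref{beyond}(2).\hfill$\Box$

\medskip\noindent
{\bf Step (III): The threshold for positivity.}
Let $n$ be large, and let $F$ be a proper rational map with $N\le2n^{5/3}$ which is not positive. Since $N_k\ge kn/2$, Theorem \ref{rank} gives $\kappa=O(n^{2/3})$. Proposition \ref{tensor} gives $r\ge(\frac32-O(n^{-1/9}))n^{2/3}$. By Lemma \ref{count}, $s\le\kappa r$, and hence
\[
N+1\ge r(n+1-2\kappa)\ge\big(\tfrac32-O(n^{-1/9})\big)n^{5/3}.
\]

For the upper bound we give an example. Its shape was suggested by McCullough's ideals of large projective dimension \cite{Mc}. Let $e=\lceil n^{1/3}\rceil$ and write $z=(x,y)$ with $x\in\CC^e$. Divide the $y$-variables into at most $n/e$ blocks $(y_{a,j})_j$, each of length at most $e$. Let $G$ be the vector with components
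\[
x_ix_j\ \ (i<j),\qquad x_i^2-x_1^2\ \ (i\ge2),\qquad\gamma_a=\sum_jx_jy_{a,j}.
\]
The monomial $x_1^2$ is not in their span. However,
\begin{gather*}
x_1^2y_{a,i}=x_i\gamma_a-\sum_{j\ne i}(x_ix_j)y_{a,j}-(x_i^2-x_1^2)y_{a,i},\\
x_1^2x_i=x_1(x_1x_i)\ \ (i\ge2),\qquad x_1^3=x_2(x_1x_2)-x_1(x_2^2-x_1^2).
\end{gather*}
So $x_1^2z$ is a linear image of $z\otimes G$. Put $A=|G|^2-\epsilon|x_1|^4$. For small $\epsilon>0$, the polynomial $|z|^2A$ is a sum of squared moduli of linear combinations of the components of $z\otimes G$.

Let $Q=1+\frac12|x|^2+\eta A$. Then
\[
1-(1-|z|^2)Q=\big(|z|^2-\tfrac12|x|^2\big)+\big(\tfrac12|x\otimes z|^2-\eta A\big)+\eta|z|^2A .
\]
The components of $G$ are linear combinations of those of $x\otimes z$. So for small $\eta>0$ each of the three terms is a sum of squared moduli. The right side is therefore $|F|^2$ for a proper cubic map $F$ with at most
\[
n\big(\tfrac12e(e+3)+n/e\big)=\tfrac32n^{5/3}+O(n^{4/3})
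\]
components. As $Q$ has a negative square, $F$ is not positive. This proves Theorem \ref{beyond}(1).\hfill$\Box$

\section{Proof of Theorem \ref{wild}}

As in the constructions of L\o w \cite{Lo} and Forstneri\v c \cite{Fo2}, we add peak functions in nearly orthogonal directions. We make the directions orthogonal to a high jet of the previous map, in the spirit of K\"all\'en's refinement \cite{Ka} of Nash's iteration. At each stage the remaining defect is written exactly as a sum of squares. For this we use a quantitative form of the argument of Catlin and D'Angelo \cite{CD}.

Put $L=3m+4$ and $M=L+n+1$. In this section all constants $C$ depend only on $n$ and $m$. The function $\varrho(z,w)=|1-\la z,w\ra|^{1/2}$ is a metric on $\Sp$, and its balls of radius $t\le\sqrt2$ have measure comparable to $t^{2n}$ \cite[\S5.1]{Ru}. For an integer $D\ge1$ put $W(z,w)=1+D\varrho(z,w)^2$. Then
\begin{equation}\label{W}
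W(z,w)\le2W(z,y)W(y,w),\qquad\int W(z,w)^{-n-1}\,dS(w)\le CD^{-n}.
\end{equation}
The polynomial
\[
\chi(t)=t^D\Big(\frac{1+t+\cdots+t^{D-1}}D\Big)^M
\]
has degree at most $(M+1)D$. Also $\chi(1)=1$, and $|\chi'|\le(M+1)D$ on the closed unit disc. For $z,w\in\Sp$ it follows that
\begin{equation}\label{chi}
|\chi(\la z,w\ra)|\le CW(z,w)^{-M},\qquad\gamma^{-2}:=\int|\chi(\la z,w\ra)|^2dS(w)\ge C^{-1}D^{-n}.
\end{equation}
The number $\gamma$ does not depend on $z$.

\begin{lemma}\label{bern}
Let $p$ be a polynomial of degree at most $d$, $d\ge1$, with values in a Hilbert space and with $|p|\le1$ on $\Sp$. Let $z,\xi\in\Sp$, and let $l$ be $1$ or $2L$. Then
\[
|p(z)-\mathcal Tp|\le C\big(d\,\varrho(z,\xi)^2\big)^{l/2},
\]
where $\mathcal Tp$ is a linear combination of the derivatives of $p$ at $\xi$ of order less than $l$. Its coefficients depend only on $z,\xi,l$. For $l=1$, $\mathcal Tp=p(\xi)$.
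\end{lemma}

\begin{proof}
The maximum principle gives $|p(w)|\le\max(1,|w|)^d$ on $\CC^n$. Write $z=t\xi+z'$ with $z'\perp\xi$, and put $\varrho=\varrho(z,\xi)$. Then $|t-1|=\varrho^2$ and $|z'|^2\le2\varrho^2$. The curve $w(\tau)=\xi+\tau z'+\tau^2(t-1)\xi$ satisfies $w(1)=z$ and $|w(\tau)|\le1+2|\tau|^2\varrho^2$. By Cauchy's estimates, the Taylor coefficients $b_j$ of $p(w(\tau))$ satisfy $|b_j|\le e^2(d\varrho^2)^{j/2}$. Put $\mathcal Tp=\sum_{j<l}b_j$. If $d\varrho^2\le1/4$, sum the remaining terms. Otherwise estimate $p(z)$ and $\mathcal Tp$ separately.
\end{proof}

\begin{lemma}\label{sos}
Let $h(z,w)=\ov{h(w,z)}$ be a polynomial of degree at most $(M+2)D$ in each of $z$ and $\ov w$. Suppose that $|h|\le\eta W^L$ on $\Sp\times\Sp$. Then for every $c\ge C\eta$ there is a holomorphic polynomial map $P$ of degree at most $(2M+3)D$ with $|P(z)|^2=c+h(z,z)$ on $\Sp$.
\end{lemma}

\begin{proof}
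Let $\mathcal P\subset L^2(\Sp)$ be the space of holomorphic polynomials of degree at most $(2M+3)D$. Its dimension $\nu$ is at most $CD^n$. The kernel $h(z,w)\chi(\la z,w\ra)$ defines a self-adjoint operator on $\mathcal P$. By \eqref{W}, \eqref{chi} and Schur's test, its norm is at most $C\eta D^{-n}$. Let $(e_i)$ be an orthonormal basis of eigenvectors, with eigenvalues $\mu_i$. By unitary invariance $\sum|e_i|^2=\nu$ on $\Sp$. Hence on $\Sp$,
\[
c+h(z,z)=\sum_i(c/\nu+\mu_i)\,|e_i(z)|^2,
\]
and the coefficients are nonnegative when $c\ge C\eta$.
\end{proof}

Let $K\ge2M+4$ be a large integer, to be fixed in terms of $n$ and $m$. Put $\delta_j=K^{-(m+1)j}$ and $\epsilon=K^{-2m-3}$. We construct polynomial maps $F_j=\phi_1+\cdots+\phi_j$ into a fixed space $\CC^N$, and polynomial maps $P_j$ into spaces $\CC^{q_j}$, with these properties:
\begin{enumerate}
\item[(a)] The terms of $\phi_j$ have degrees in $[K^j,(M+2)K^j]$, and $|\phi_j|\le C\delta_{j-1}$ on $\Sp$.
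\item[(b)] $\deg P_j\le(2M+3)K^j$, and on $\Sp$ we have $|P_j|\le2\delta_j$ and $|F_j|^2+|P_j|^2=1-\delta_{j+1}^2$.
\end{enumerate}
Start with $F_0=0$ and $P_0=(1-\delta_1^2)^{1/2}$. Suppose that $F_j$ and $P_j$ are given, and put $D=K^{j+1}$ and $\delta=\delta_j$.

\medskip\noindent
{\bf Step (I): Localizing the defect.}
Let $\Xi\subset\Sp$ be a maximal $D^{-1/2}$-separated set. Partition $\Sp$ into Borel sets $\Omega_\xi$, $\xi\in\Xi$, where $\Omega_\xi$ lies within distance $D^{-1/2}$ of $\xi$. Comparison with the integral in \eqref{W} gives
\begin{equation}\label{sum}
\sum_{\xi\in\Xi}W(z,\xi)^{-n-1}\le C .
\end{equation}
Let $\Psi_\xi(z)\in L^2(\Omega_\xi,\CC^{q_j})$ be the function $y\mapsto\gamma\chi(\la z,y\ra)P_j(z)$. It is a polynomial in $z$ whose terms have degrees in $[D,(M+2)D]$. By \eqref{chi} and (b), on $\Sp$,
\begin{equation}\label{Psi}
\sum_\xi|\Psi_\xi|^2=|P_j|^2,\qquad|\Psi_\xi(z)|\le C\delta\,W(z,\xi)^{-M}.
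\end{equation}
Take a maximal $\epsilon D^{-1/2}$-separated subset of $\{z\in\Sp:W(z,\xi)\le1/\epsilon\}$. It has at most $C\epsilon^{-3n}$ points. Let $E_\xi$ be the span of the values of $\Psi_\xi$ at these points, and let $\pi_\xi$ be the orthogonal projection onto $E_\xi$. Then
\begin{equation}\label{proj}
|(I-\pi_\xi)\Psi_\xi(z)|\le C\epsilon\delta\qquad(z\in\Sp).
\end{equation}
This follows from Lemma \ref{bern} with $l=1$ where $W(z,\xi)\le1/\epsilon$, and from \eqref{Psi} elsewhere.

\medskip\noindent
{\bf Step (II): Choosing the directions.}
Let $J_\xi\subset\CC^N$ be the span of the derivatives of $F_j$ at $\xi$ of order less than $2L$. Its dimension is at most $C$. Apply Lemma \ref{bern} with $l=2L$ to each $\phi_i$, and use (a). For $w\in\Sp$ we get
\begin{equation}\label{jet}
\operatorname{dist}(F_j(w),J_\xi)\le C\sum_{i=1}^j\delta_{i-1}K^{iL}\varrho(w,\xi)^{2L}
\le C\delta K^{m+1-L}W(w,\xi)^L=C\epsilon\delta\,W(w,\xi)^L .
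\end{equation}
Call distinct $\xi,\xi'\in\Xi$ \emph{neighbors} if $W(\xi,\xi')\le1/\epsilon$. Each point has at most $C\epsilon^{-n}$ neighbors. Fix an integer $N\ge C\epsilon^{-4n}$; it does not depend on $j$. We can then choose linear isometries $I_\xi:E_\xi\to\CC^N$, one after another, so that the range of $I_\xi$ is orthogonal to $J_\xi$ and to the ranges attached to its neighbors. Define
\[
\phi=\phi_{j+1}=\sum_\xi I_\xi\pi_\xi\Psi_\xi .
\]
Property (a) follows from \eqref{sum} and \eqref{Psi}. Its constant comes from (b) alone, so it does not grow with $j$.

\medskip\noindent
{\bf Step (III): The new defect.}
Put
\[
h(z,w)=\sum_\xi\la\Psi_\xi(z),\Psi_\xi(w)\ra-\la\phi(z),\phi(w)\ra-\la\phi(z),F_j(w)\ra-\la F_j(z),\phi(w)\ra .
\]
We estimate $h$ on $\Sp\times\Sp$, using \eqref{sum} and \eqref{Psi} each time. Expand $\la\phi(z),\phi(w)\ra$ as a sum over pairs $(\xi,\xi')$.

By \eqref{proj}, the terms with $\xi=\xi'$ differ in total from the first sum in $h$ by at most $C\epsilon\delta^2$. Neighbors contribute nothing. For the remaining pairs, \eqref{W} gives
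\[
1\le4\epsilon\,W(z,\xi)\,W(z,w)\,W(w,\xi'),
\]
so they contribute at most $C\epsilon\delta^2W(z,w)$. Finally, by \eqref{jet} and \eqref{W},
\[
|\la\phi(z),F_j(w)\ra|\le C\epsilon\delta^2\sum_\xi W(z,\xi)^{-M}W(w,\xi)^L\le C\epsilon\delta^2W(z,w)^L,
\]
and the last term of $h$ is symmetric to this one. Altogether,
\[
|h|\le C\epsilon\delta^2W^L=CK^{-1}\delta_{j+1}^2W^L .
\]
By (b) and \eqref{Psi}, $h(z,z)=1-\delta_{j+1}^2-|F_{j+1}(z)|^2$ on $\Sp$. Fix $K$ so large that Lemma \ref{sos} applies with $c=\delta_{j+1}^2-\delta_{j+2}^2$ and that $|h(z,z)|\le\delta_{j+1}^2$. This choice does not depend on $j$ or $N$. The lemma gives $P_{j+1}$ satisfying (b), and the induction is complete.

\medskip\noindent
{\bf Step (IV): The limit.}
A polynomial of degree $d$ grows by at most a factor $e$ from $\BB^n$ to $(1+1/d)\BB^n$. So (a) and Cauchy's estimates give
\[
\|\phi_j\|_{C^m(\ov{\BB^n})}\le CK^{jm}\delta_{j-1}=CK^{m+1-j}.
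\]
Hence $F=\sum\phi_j$ belongs to $C^m(\ov{\BB^n})$. By (b), $|F|=1$ on $\Sp$. Since $F(0)=0$, the map $F:\BB^n\to\BB^N$ is proper.

Each $F_j$ has $|F_j|<1$ on $\Sp$, so infinitely many $\phi_j$ are nonzero. By (a), the homogeneous expansion of $F$ therefore has infinitely many nonzero terms and arbitrarily long runs of zero terms. The homogeneous terms of a rational map eventually satisfy a linear recurrence of fixed length, so a long run of zeros would force all later terms to vanish. Thus $F$ is not rational.\hfill$\Box$

\bigskip\noindent
{\bf Remark A}: We do not know whether Theorem \ref{main} holds for maps that are only H\"older continuous with some exponent less than one. The maps of Theorem \ref{wild} have very large codimension and do not bear on this question. We also do not know the least $N$ for which a non-rational Lipschitz proper map exists. Our results show that it is finite and at least $n(n+1)/2$. The endpoint $N=n(n+1)/2$, which \cite{HJX2} covers for $C^3$ maps, is not covered here.

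\medskip\noindent
{\bf Remark B}: The polynomial $A$ in Step (III) of \S5 is not a sum of squares, while $|z|^2A$ is a sum of at most $\frac32n^{5/3}+O(n^{4/3})$ squares. So the lower bound in Ebenfelt's weak sum of squares conjecture \cite{Eb,WYZ} cannot be replaced by one that is quadratic in $n$.

\end{document}
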